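\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\Art}{\mu_{\mathrm{Art}}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\im}{im}

\title{Heights of Special Points and the Colmez Conjecture}
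\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Colmez conjecture, which expresses the Faltings height of a CM abelian variety through logarithmic derivatives of Artin $L$-functions. We prove it for each eigencomponent of the height, and so evaluate the heights of special points on quaternionic Shimura varieties of any dimension. The main step is a sharp lower bound for each component, obtained by applying the product formula to a long chain of theta lifts. The averaged Colmez formula turns these bounds into equalities.
\end{abstract}

\maketitle

\section{Introduction}

In this article we compute the Faltings height of every abelian variety with complex multiplication by the ring of integers of a CM field. Zhao \cite{Zha23} wrote the height of a special point on a quaternionic Shimura variety as a combination of such heights. On a Shimura curve this combination is the average over all CM-types, whose value is known by \cite{AGHM18,YZ18}. In higher dimension the individual heights are needed. Their values were conjectured by Colmez \cite{Col93}, and we prove his conjecture.

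\subsection{Statement of Main Theorem}

Let $E$ be a CM field of degree $2g$ and absolute discriminant $d_E$, and let $\Phi\subset\Hom(E,\overline\Q)$ be a CM-type. Let $h(\Phi)$ be the stable Faltings height of an abelian variety of type $(\mc O_E,\Phi)$, for the metric $\|\alpha\|^2=(2\pi)^{-g}|\int\alpha\wedge\bar\alpha|$.

For $\tau\in\Phi$, let $a_{\Phi,\tau}$ be the indicator function of $\{x\in\Gal(\overline\Q/\Q):x\tau\in\Phi\}$, and set $A_\Phi=\sum_{\tau\in\Phi}a_{\Phi,\tau}$. We write $a^0$ for the average of the conjugates of a function $a$, and $a^\vee(x)=a(x^{-1})$. Let $Z(\cdot,s)$ and $\Art$ be the linear forms on class functions which send an Artin character $\chi$ to $L'(\chi,s)/L(\chi,s)$ and to the logarithm of its conductor. Our $L$-functions have no gamma factors.

\begin{thm}\label{thm:main}
For every CM field $E$ and every CM-type $\Phi$,
\[h(\Phi)=-Z(A^0_\Phi,0)-\frac12\Art(A^0_\Phi)+\frac g2\log2\pi.\]
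\end{thm}

Yuan and Zhang \cite[Sec.~2]{YZ18} decompose $h(\Phi)$ into components $h(\Phi,\tau)$. We determine each of them.

\begin{thm}\label{thm:component}
For every $\tau\in\Phi$,
\[h(\Phi,\tau)=-Z\bigl((a^0_{\Phi,\tau})^\vee,0\bigr)-\Art(a^0_{\Phi,\tau})+\frac1{4g}\log d_E+\frac12\log2\pi.\]
\end{thm}

By the comparison in \cite{Zha25}, this is the geometric form of Colmez's product formula for periods \cite[Conj.~II.2.11]{Col93}. It is stronger than Theorem \ref{thm:main}, which only involves functions with $a=a^\vee$.

\begin{cor}
Let $\phi$ be a partial CM-type of $E$, and let $B_\phi(x)=\frac12(|\phi\cap x\phi|-|\bar\phi\cap x\phi|)$. Then
\[\frac1{2^{g-|\phi|}}\sum_{\Phi\supset\phi}h(\Phi)-\frac{g-|\phi|}{g2^g}\sum_\Phi h(\Phi)=-Z(B_\phi^0,0)-\frac12\Art(B_\phi^0).\]
\end{cor}
\begin{proof}
Since $A_\Phi=g/2+B_\Phi$, the case of a full CM-type is Theorem \ref{thm:main}. Write $B_\phi$ as a sum over pairs $(\tau,\tau')\in\phi^2$. A term changes sign when one of $\tau,\tau'$ is conjugated, and all diagonal terms have the same class average. The formula follows by averaging over $\Phi$.
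\end{proof}

By \cite[Thm.~1.1]{Zha23}, the left side is half the height of the special point of type $\phi$ on a quaternionic Shimura variety, up to explicit logarithms of discriminants.

\subsection{Motivation}

For $g=1$, Theorem \ref{thm:main} is the Chowla--Selberg formula. Colmez \cite{Col93} and Obus \cite{Obu13} proved it when $E/\Q$ is abelian, and Yang \cite{Yan10} obtained the first non-abelian cases. The average over all $\Phi$ was proved by Andreatta, Goren, Howard and Madapusi Pera \cite{AGHM18}, and by Yuan and Zhang \cite{YZ18}. It supplies the height bound in the proof of the Andr\'e--Oort conjecture \cite{Tsi18,PST21}, and it implies further individual cases \cite{BSM18,YY18}. However, the averaged formula only concerns characters induced from quadratic ones, so it cannot separate an Artin character from its Galois conjugates. Zhao \cite{Zha25} reduced Theorem \ref{thm:main} to a height formula on quaternionic Shimura surfaces, which remained open.

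\subsection{Idea of the Proof}

Let $\Delta$ be the left side of Theorem \ref{thm:component} minus the right side. By the averaged formula, it is enough to show that $\Delta\ge0$. Put $c=d_E^{1/2g}/2\pi$.

The derivatives of order $w$ of a theta function in the direction $\tau$ are algebraic numbers. Their size involves $h(\Phi,\tau)$, and their divisibility by $p$ involves the Euler factor at $p$ of the $L$-function. They form the kernel of a theta lift from a definite unitary group of rank $n$ to a larger one. The product of the norms of this operator over all places is at most about $(e^{\Delta}\sqrt{cn})^w$. We compose $m$ such lifts, starting from ranks $n_0,\dots,n_{m-1}$, and restrict the result to a hyperplane. If the source has level $N$, the determinant of this map gains a factor of almost $N^{-w/2}$ per dimension. We show that the map keeps at least half of its rank when $N$ is almost as large as $\prod cn_j$. The product formula then gives $m\Delta\ge-o(m)$.

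This architecture comes from the work of Alp\"oge and Claude on the Riemann hypothesis \cite{AC26}, as outlined in Liu's account \cite{Liu26} of a shorter arrangement by Sernau. From it we take the chain of definite theta lifts as an amplifier for the divisibility of theta derivatives, its comparison with a Bessel period, and the auxiliary prime $N$ at which the source is ramified. There the Chowla--Selberg formula is an input, and the output is a bound for a sum over primes. Here the prime number theorem is an input, and the output is a bound for an unknown period.

Two choices keep our argument short. We use a single very large weight, so that no estimates for Selmer groups are needed. We also let $n_j$ grow like $j^2$. This moves the relevant Poincar\'e series into a cusp, where Siegel's mean value theorem replaces the study of orbital integrals. No result of \cite{AC26,Liu26} is used.

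\subsection{Structure of the Article}

Section \ref{sec:heights} reduces the theorems to an inequality and fixes the parameters. Sections \ref{sec:theta} and \ref{sec:lifts} estimate the theta lifts at all places. Section \ref{sec:periods} relates their non-vanishing to a Bessel period, and Sections \ref{sec:real} and \ref{sec:poincare} show that this period is often nonzero. The product formula is applied in Section \ref{sec:end}.

\section{CM-types and Faltings Heights}\label{sec:heights}

For $p\le\infty$, we write $\E_p$ for the average over embeddings $\iota\colon\overline\Q\to\C_p$, where $\C_\infty=\C$. The product formula reads $\sum_p\E_p\log|\iota x|=0$. We write $\rd$ for the root discriminant of $E$, and $\mu(E)$ for its roots of unity.

\subsection{Reduction to an Inequality}

Let $\mc A$ be an abelian scheme of type $(\mc O_E,\Phi)$ over the integers of a large number field. Let $\Omega(\mc A)_\tau$ be the largest quotient of the Hodge bundle on which $\mc O_E$ acts through $\tau$. By definition, $h(\Phi,\tau)$ is half the normalized degree of $\Omega(\mc A)_\tau\otimes\Omega(\mc A^t)_{\bar\tau}$, metrized by the Hodge pairing. It does not depend on $\mc A$ \cite[Thm.~2.2]{YZ18}.

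Suppose that $\mc A$ has a principal polarization inducing conjugation on $E$, with Hermitian form $H_\iota$ at $\iota$. If $D$ generates the $\tau$-eigenline of $\Lie\mc A$ over $\overline\Z$, the definition becomes
\begin{equation}\label{eq:height}
h(\Phi,\tau)=\E_\infty\log\|D\|_\iota,\qquad\|D\|_\iota^2=\pi H_\iota(\iota D,\iota D).
\end{equation}

Put $u=a^0_{\Phi,\tau}$. Then $u-\frac12$ is a combination of totally odd characters. With $\gamma$ Euler's constant, define
\[\Delta(\Phi,\tau)=h(\Phi,\tau)-Z(u-\tfrac12,1)+\frac\gamma2-\frac12\log\frac{\rd}{2\pi}.\]

\begin{thm}\label{thm:ineq}
We have $\Delta(\Phi,\tau)\ge0$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:component}]
For totally odd $\chi$, the functional equation gives
\[Z(\chi^\vee,0)+Z(\chi,1)=\chi(1)(\gamma+\log2\pi)-\Art(\chi).\]
Also $Z(1,0)=\log2\pi$. So $\Delta(\Phi,\tau)$ is the left side of Theorem \ref{thm:component} minus the right side.

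Let $d_\Phi$ be the normalized norm of the discriminant of the image of $\mc O_E\otimes\overline\Z$ in $\overline\Z{}^\Phi$. By \cite[Thm.~2.3]{YZ18} and \cite[Prop.~I.2.6]{Col93},
\[h(\Phi)=\sum_{\tau\in\Phi}h(\Phi,\tau)-\tfrac12\log d_\Phi,\qquad\Art(A^0_\Phi)=\tfrac12\log d_E-\log d_\Phi.\]
Hence $\sum_\tau\Delta(\Phi,\tau)$ is the left side of Theorem \ref{thm:main} minus the right side. The averaged Colmez formula \cite[Thm.~A]{AGHM18}, \cite[Thm.~1.1]{YZ18} says that these differences sum to zero over all $\Phi$. By Theorem \ref{thm:ineq}, every $\Delta(\Phi,\tau)$ vanishes.
\end{proof}

\begin{lem}\label{lem:extend}
Suppose that $(E,\Phi)$ is induced from $(E_0,\Phi_0)$, and that $\sigma\in\Phi$ extends $\tau_0$. Then $\Delta(\Phi,\sigma)=\Delta(\Phi_0,\tau_0)$.
\end{lem}
\begin{proof}
The function $u$ is unchanged. Take $\mc A=\mc A_0\otimes_{\mc O_{E_0}}\mc O_E$, whose dual is $\mc A_0^t\otimes\mathfrak d_{E/E_0}^{-1}$, where $\mathfrak d$ denotes the different. The line bundle defining the height is multiplied by $\sigma(\mathfrak d_{E/E_0}^{-1})$, with the same metric. So the height and $\frac12\log\rd$ increase by the same amount.
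\end{proof}

\subsection{Choice of Parameters}

Fix $(E_0,\Phi_0,\tau_0)$ and write $\Delta=\Delta(\Phi_0,\tau_0)$. Fix $\delta=-\bar\delta\in E_0$ such that $\Tr(\delta x\bar y)$ is a Riemann form for $\Phi_0$. Let $d_0$ be the product of the primes that ramify in $E_0$ or at which $\delta$ is not a unit. Choose primes $d_i\equiv-1\pmod{8d_{i-1}}$ for $i=1,2,3$, with $d_3\equiv1\pmod{d_1}$. Let $E_1$ be the Galois closure of $E_0(\sqrt{-d_1},\sqrt{-d_2},\sqrt{-d_3})$. All implied constants depend only on these choices.

Let $m$ be an even integer tending to infinity. Choose $2^s\asymp\exp((\log m)^2)$. From now on $E=E_1(\zeta_{2^s})$, with totally real subfield $F$ of degree $f$, induced type $\Phi$, and $\sigma\in\Phi$ extending $\tau_0$. We have $f\asymp\rd\asymp2^s$, and we put $c=\rd/2\pi$.

Every prime dividing $2d_0d_1d_2d_3$ splits in one of the fields $\Q(\sqrt{-d_i})$, so the places above it split in $E/F$. Thus $E/F$ is unramified at all finite places. There is an ideal $\fa$, supported above these primes, with $\fa\bar\fa=(\delta\mathfrak d_E)^{-1}$.

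If the places above $p$ are inert in $E/F$, then a power of Frobenius is complex conjugation, which is nontrivial on $E_1$. So the $2$-part of the order of Frobenius divides $[E_1:\Q]$, and $p\equiv\pm1\pmod{2^{s-O(1)}}$. Therefore
\begin{equation}\label{eq:inert}
\sum_{p\le x,\ p\text{ inert}}\frac{\log p}{p-1}\ll2^{-s}(\log x)^2.
\end{equation}

Choose multiples $k\asymp m^{10}$ and $\kappa\asymp f^{10}$ of $2|\mu(E_0)|$, and set
\[n_j=k+\kappa j^2\quad(0\le j\le m).\]
Note that $\log\kappa\asymp(\log m)^2$. Choose a prime $N\equiv1\pmod{2^s}$ with
\begin{equation}\label{eq:N}
N\asymp(\kappa\,\rd)^{-2}\prod_{j=1}^{m-1}cn_j.
\end{equation}
It exists by the prime number theorem in progressions \cite[Ch.~20]{Dav00}, since $\log N\asymp m\log\kappa$ and the real characters modulo $2^s$ have bounded conductor.

Write $N=\varpi\bar\varpi$ in $\Z[i]$. The letter $\fq$ always denotes a prime of $E$ dividing $\bar\varpi$. Its norm is $N^{O(1)}$. Let $\chi$ be the quadratic character of its residue field, extended by $\chi(0)=0$. Finally, choose an integer $w\asymp\kappa^{10}$ with $\sigma(\zeta)^w=\prod_\fq\chi(\zeta\bmod\fq)$ for all $\zeta\in\mu(E)$.

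We call a positive number \emph{negligible} if its logarithm is $O(\kappa^4)$. We write $\doteq$ for equality up to an algebraic factor whose $N$-adic absolute values are all negligible.

Let $Y$ be a Hermitian space of rank $n$ over $E$ with a unimodular lattice. Give the stabilizer of the lattice volume $1$, and give each real group the measure that matches the probability measure on its compact form. Write $[G]=G(F)\backslash G(\A)$. The mass formula \cite{GHY01} says that $[U(Y)]$ has volume
\begin{equation}\label{eq:mass}
M_n=2\prod_{i=1}^n\Bigl(\frac{\rd^{\,i-1/2}(i-1)!}{(2\pi)^i}\Bigr)^fL(\chi_{E/F}^i,i).
\end{equation}

\section{Theta Functions}\label{sec:theta}

\subsection{Weil Representations}

For Hermitian spaces $Y,Y'$ over $E$, give $\Hom(Y,Y')$ the symplectic form $\langle x,x'\rangle=\Tr_{E/\Q}(\delta\operatorname{tr}(x'^*x))$. Let $\psi$ be the standard character of $\A_\Q/\Q$. Let $\omega=\omega_{Y,Y'}$ be the adelic Weil representation, with Heisenberg action $\rho$ and theta functional $\theta$. An action of $U(Y)\times U(Y')$ on it is called a splitting. Two splittings differ by characters of the determinants.

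Choose $\alpha\in\mc O_E$ with $\alpha+\bar\alpha=1$. Unimodular lattices $L,L'$ give the self-dual lattice $\fa\Hom(L,L')$. Let $\varphi^0\in\omega_\fin$ be a unit vector with $\rho(x)\varphi^0=(-1)^{\langle x,\alpha x\rangle}\varphi^0$ on this lattice.

At a split place $\fp\bar\fp$, the local representation is the Schwartz space of $\Hom(Y_\fp,Y'_\fp)$, and $\varphi^0$ is the indicator function of the lattice. The $\fp$-part of the Heisenberg group acts by translations and the $\bar\fp$-part by characters. Up to a character, $(g,h)$ sends $\varphi(x)$ to $\varphi(h^{-1}xg)$.

If $Y$ and $Y'$ are positive definite and $\varphi\in\omega_\fin$, we set
\[\vartheta_\varphi(z)=e^{\pi H(z,z)/2}\,\theta(\rho(z)\varphi^0_\infty\otimes\varphi),\]
where $\varphi_\infty^0$ is the vacuum vector. This is a holomorphic theta function on $\Hom(Y,Y')\otimes_\Q\mathbb R$.

\subsection{Derivatives along an Eigenline}

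Let $A/\overline\Q$ be the principally polarized abelian variety with $A(\C)=\C^\Phi/\fa$, and take $D$ as in \eqref{eq:height} for the embedding $\sigma$. Let $\mc P$ be the Poincar\'e bundle on $A\times A$, and put $\mc L=(1,\alpha)^*\mc P$. This bundle defines the polarization. It does not depend on $\alpha$, because two choices differ by some $\beta-\bar\beta$ with $\beta\in\mc O_E$.

Choose a nonzero section $\mathbf s$ of $\mc L$. Let $\|\mathbf s\|_\iota$ be its $L^2$-norm when $\iota$ is complex, and its norm on the rigidified integral model otherwise. Moret-Bailly's formula \cite[Thm.~4.10]{Bos96} gives
\begin{equation}\label{eq:MB}
\sum_p\E_p\log\|\mathbf s\|_\iota=\tfrac12h(\Phi)+O(f)=O(f).
\end{equation}
We scale $\theta$ so that, in rank one, $\vartheta_{\varphi^0}$ is the reduced theta function of $\mathbf s$. For $t\in E$ and $z\in\C$, put $\vartheta_t(z)=\vartheta_{\rho(t)\varphi^0}(zD)$.

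Let $\iota$ be a $p$-adic embedding, and let $\fp$ be the prime of $E$ induced by $\iota\sigma$. Let $u_\iota(j)$ be the proportion of elements $x$ of the local Weil group, among those lifting the $j$-th power of arithmetic Frobenius, for which $x\iota\sigma\in\iota\Phi$. Put
\[Z_\iota=\sum_{j\ge1}u_\iota(j)p^{-j}.\]
Part (1) of the next lemma is classical. See \cite{BK10}, which also proves integrality at ordinary primes.

\begin{lem}\label{lem:theta}
\begin{enumerate}
\item The series $\vartheta_t$ lies in $\overline\Q[[z]]$. Its conjugates are the corresponding series for the conjugates of $(A,D,\mathbf s,t)$, up to roots of unity.
\item If $t\in\fa_{\bar\fp}$, then $|\iota\vartheta_t^{(j)}(0)|\le\|\mathbf s\|_\iota$ for all $j$.
\item If moreover $\fp\ne\bar\fp$, then $\iota\vartheta_t$ converges on the disc $|z|<p^{-Z_\iota}$, and is bounded there by $\|\mathbf s\|_\iota$.
\end{enumerate}
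\end{lem}
\begin{proof}
Pull $\mc P$ back along $(z,z')\mapsto(\exp zD,\exp z'D)$, and let $B(z,z')$ be its Appell--Humbert trivialization. It is multiplicative in each variable, and
\begin{equation}\label{eq:CM}
B(\sigma(\beta)z,z')=B(z,\sigma(\bar\beta)z')\qquad(\beta\in\mc O_E).
\end{equation}
Two bimultiplicative formal trivializations differ by a factor $\exp(Czz')$, so these properties characterize $B$. Hence $B$ is algebraic and compatible with conjugation.

Choose $0\ne\beta\in\mc O_E$ with $\bar\beta t\in\fa$. Then $\vartheta_t(\sigma(\beta)z)$ is the quotient of a section of $\beta^*\mc L$ by $B(\sigma(\beta)z,\sigma(\alpha\beta)z)$. This section is the image of $\beta^*\mathbf s$ under an element of finite order of the theta group, so it is algebraic and has norm $\|\mathbf s\|_\iota$. This proves (1). In (2) and (3) we may take $\beta$ prime to $\fp$. It remains to compare $B(z,\sigma(\alpha)z)$ with an integral trivialization of $\mc L$.

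Let $B_0$ be an integral trivialization of $\mc P$ over the formal group, compatible with both rigidifications. Write
\[q=\log(B/B_0)=\sum_{i,j\ge1}q_{ij}\frac{z^iz'^j}{i!\,j!}.\]
Call a series Hurwitz if all of its derivatives at $0$ are integral. Integral functions on the formal group pull back to Hurwitz series, and the formal $\exp$ and $\log$ preserve them. By bimultiplicativity, $q(z+z'',z')-q(z,z')-q(z'',z')$ is Hurwitz. So $q_{ij}$ is integral for $i\ge2$, and likewise for $j\ge2$. By \eqref{eq:CM}, every $\sigma(\beta-\bar\beta)q_{11}$ is integral. Since $E/F$ is unramified, $q_{11}$ is integral. This proves (2).

We claim that $z\mapsto\exp zD$ maps the disc $|z|<p^{-Z_\iota}$ analytically to the formal group. Let $\omega'$ generate the $\sigma$-eigenline of the integral de Rham cohomology of $A^t$. Let $\beta$ generate $\mc O_{E,\fp}$ over $\Z_p$, and put $e=\sum_\tau v_p(\sigma\beta-\tau\beta)$, summed over the $\tau\notin\Phi$ that induce $\fp$. The image of $\omega'$ in $\Lie\mc A$ is $D$ times an element of valuation $e$. Colmez proves that the period of $\omega'$ along a generator of the Tate module has valuation
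\[\sum_{j\ge1}(1-u_\iota(j))p^{-j}+e;\]
see \cite[Thms.~I.2.1, II.1.1 and Prop.~I.2.6]{Col93}. Hence every $x\in T_pA^t$, viewed as a character of the formal group, satisfies $v_p(dx(D))\ge\frac1{p-1}-Z_\iota$. So $\exp(z\,dx(D))$ converges on our disc. The rigid generic fiber of $\mc A[p^\infty]$ is the fiber product of $\Lie A$ and $\Hom(T_pA^t,\widehat{\mathbb G}_m)$ over $\Hom(T_pA^t,\mathbb G_a)$ \cite{Far19}. The claim follows.

On the square of this disc, $q(pz,pz')-p^2q(z,z')$ is therefore the logarithm of a principal unit. As $q$ converges near $0$, it converges on the whole square. If $\fp\ne\bar\fp$, we may choose $\alpha$ with $\iota\sigma(\alpha)$ arbitrarily small. Since $q(z,0)=0$, this makes $q(z,\sigma(\alpha)z)$ arbitrarily small on a given closed subdisc. Its exponential is then a unit there, which proves (3).
\end{proof}

\section{Theta Lifts}\label{sec:lifts}

\subsection{The Chain}

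Let $X_j=E^{n_j}$, with the standard Hermitian form and lattice $\Lambda_j$. We write $b$ for the last basis vector of any $X_j$.

The $n_j$ are even, so $\omega_{X_j,X_{j+1}}$ has an automorphic splitting which fixes $\varphi^0$ under the stabilizers of the lattices. It acts on the vacuum by powers of $\prod_{\tau\in\Phi}\tau(\det)^{|\mu(E_0)|}$. This character of $U(1)$ factors through the norm to $E_0$, so it is trivial on $\mu(E)$ and extends to an unramified automorphic character. We twist by its powers so that the vacuum is fixed.

At each $\fq$, let $\mathsf t=\operatorname{diag}(1,\dots,1,N^{-1})\in\GL(X_{j,\fq})$, and put $\Lambda_j^+=\mathsf t\Lambda_j$. Let $J$ be the common stabilizer of $\Lambda_j$ and $\Lambda_j^+$ at $\fq$. We view $\chi$ as a character of $J$ through its action on the line $\Lambda_{j,\fq}^+/\Lambda_{j,\fq}$.

Let $\Pol_j$ be the space of homogeneous polynomials of degree $w$ on $X_j\otimes_\sigma\overline\Q$. Let $S_j$ be the space of $U(X_j)(F)$-equivariant functions $P\colon U(X_j)(\A_\fin)\to\Pol_j$ which transform by $\chi$ under each $J$, and which are fixed by the stabilizer of $\Lambda_j$ away from $N$. Put
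\[\|P\|_\iota=\sup_{g,v}|\iota P(g)(v)|.\]
Here $v$ runs over the unit ball of $X_j\otimes_{\iota\sigma}\C_p$ when $p=\infty$, and over the lattice spanned by $g\Lambda_j$ otherwise.

Let $\mc M=\Hom(\Lambda_{j,\fq},\Lambda_{j+1,\fq})$, and let $\psi_\fq$ be the local additive character. Define Schwartz functions at $\fq$ by
\[\varphi_+(x)=\sum_{\xi}\chi(\xi(b))\psi_\fq(\xi(xb)/N)1_{\mc M}(x),\qquad\varphi_-=\sum_{\xi}\chi(\xi(b))1_{\mc M+b\otimes\xi/N}.\]
Here $\xi$ runs over the linear forms modulo $N$ on $\Lambda_{j+1,\fq}$ and on $\Lambda_{j,\fq}$, respectively. Both functions are sums of vectors $\pm\rho(t)\varphi^0$. For $\varphi_+$ the $t$ are integral at $\fq$, and for $\varphi_-$ they are integral at $\bar\fq$. A Gauss sum shows that
\[\varphi_+(x)\doteq\sum_a\chi(a)\,1[x\in\mc M,\ xb\equiv ab\bmod N].\]

Let $\varphi$ be $\varphi^0$ away from $N$, and one of $\varphi_\pm$ at each $\fq$. Define $\Theta_\varphi\colon S_j\to S_{j+1}$ by
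\begin{equation}\label{eq:lift}
(\Theta_\varphi P)(h)(v)=\sum_gP(g)(\partial_\xi)\,\vartheta_{\omega(g,h)\varphi}\bigl((v\otimes\xi)D\bigr)\Big|_{\xi=0}.
\end{equation}
Here $\xi$ varies in the dual of $X_j\otimes_\sigma\C$, and $g$ runs over the double cosets of principal level $N$. Their number is negligible by \eqref{eq:mass}.

A form $P$ gives automorphic forms $g\mapsto\lambda(g_\infty^{-1}P(g_\fin))$ for $\lambda\in\Pol_j^*\otimes\C$, which we call its \emph{coordinates}. The Fock space of a compact dual pair is multiplicity free. So the usual theta lift of a coordinate of $P$, by any vector $\varphi_\infty\otimes\varphi$, is a coordinate of $\Theta_\varphi P$.

For $P\in S_0$, define $P_0=P$ and $P_{j+1}=\Theta_\varphi P_j$. We use $\varphi_+$ at all $\fq$ if $j$ is even, and $\varphi_-$ at all $\fq$ if $j$ is odd. Let $Y_m=b^\perp\subset X_m$. The map that we study is
\[\mc R\colon P\longmapsto\bigl(P_m(h)(b)\bigr)_{h\in U(Y_m)(\A_\fin)}.\]

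\subsection{The Size of One Lift}

\begin{prop}\label{prop:size}
The map $\Theta_\varphi$ is defined over $\overline\Q$. There are numbers $C_{j,\iota}$, equal to $1$ for almost all $p$, such that $\|\Theta_\varphi P\|_\iota\le C_{j,\iota}\|P\|_\iota$ and
\[\sum_p\E_p\log C_{j,\iota}\le w\bigl(\Delta+\tfrac12\log(cn_j)+o(1)\bigr),\]
uniformly in $j$. Here we require $\varphi_\fq=\varphi_-$ if $\iota\sigma$ induces $\fq$, and $\varphi_\fq=\varphi_+$ if it induces $\bar\fq$.
\end{prop}
\begin{proof}
Write $n=n_j$ and $n'=n_{j+1}$. We have $\omega(g,h)\varphi^0=\sum_tc_t\rho(t)\varphi^0$, summed over distinct torsion points of $A^{nn'}$, with $\sum|c_t|^2=1$. The formulas of the Schr\"odinger model show that the $c_t$ lie in a CM field. They are integral above every $p$ at which $g$ and $h$ are trivial. Along the $\sigma$-eigenspace, $\vartheta_{\rho(t)\varphi^0}$ is a product of $nn'$ series as in Lemma \ref{lem:theta}. This gives algebraicity.

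Let $\iota$ be complex. Then $\iota\vartheta_{\omega(g,h)\varphi^0}$ is the theta function of a principally polarized abelian variety with $\mc O_E$-action. Distinct translates are orthogonal, so its $L^2$-norm is $\|\mathbf s\|_\iota^{nn'}$. For a nonzero period $x$, the number $H(x,x)$ is the sum of the absolute values of the conjugates of a nonzero element of $\mathfrak d_E^{-1}$. It is thus at least $2f/\rd$. By the mean value inequality, the sup norm is at most a negligible multiple of the $L^2$-norm.

Our kernel is a sum of a negligible number of translates of this function. So for $|v|=1$ it is bounded by a negligible multiple of $\|\mathbf s\|_\iota^{nn'}\exp(\|D\|_\iota^2|\xi|^2/2)$. For homogeneous polynomials $P,Q$ of degree $w$ in $n$ variables, integration over the unit sphere gives
\[|P(\partial)Q|\le\frac{(w+n-1)!}{(n-1)!}\sup|P|\sup|Q|.\]
By Cauchy's estimate and Stirling's formula, we may take
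\begin{equation}\label{eq:arch}
\log C_{j,\iota}=nn'\log\|\mathbf s\|_\iota+\tfrac w2(\log w-1)+w\log\|D\|_\iota+O(\kappa^4).
\end{equation}

Let $\iota$ be $p$-adic. By weak approximation we may take $g$ and $h$ trivial at $p$. All $t$ that occur are then integral at $\bar\fp$, so Lemma \ref{lem:theta}(2) allows $C_{j,\iota}=\|\mathbf s\|_\iota^{nn'}$.

Put $x=w/n$, and suppose that $p\le x$ is not inert. A multi-index $\beta\in\Z_{\ge0}^n$ of degree $w$ satisfies $v_p(\beta!)\ge\sum_i(w/p^i-n)_+$. By Lemma \ref{lem:theta}(3), we gain a further factor $p^{-e_\iota}$, where
\[e_\iota=\Bigl(\sum_{i\ge1}(w/p^i-n)_+-wZ_\iota\Bigr)_+\ge\sum_{p^i\le x}(1-u_\iota(i))\Bigl(\frac w{p^i}-n\Bigr)-\mathrm{err}_p.\]
For $p\le\sqrt x$ we have $\mathrm{err}_p\ll n\log x$. For larger $p$ we have $u_\iota(1)\in\{0,1\}$, and hence $\mathrm{err}_p\ll w/p^2$. Thus $\sum\mathrm{err}_p\log p=o(w)$. By \eqref{eq:inert}, including the inert primes also changes the sum by $o(w)$.

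Now $\E_pu_\iota(i)$ is the mean of the fixed class function $u$ on the $i$-th Frobenius coset. The prime number theorem for its Artin $L$-functions gives
\begin{multline*}
\sum_{p^i\le x}(1-\E_pu_\iota(i))\Bigl(\frac1{p^i}-\frac1x\Bigr)\log p\\
=\frac12(\log x-\gamma-1)+Z(u-\tfrac12,1)+o(1).
\end{multline*}
Combining this with \eqref{eq:arch}, \eqref{eq:height} and \eqref{eq:MB}, the total is at most
\[w\bigl(h(\Phi,\sigma)-Z(u-\tfrac12,1)+\tfrac\gamma2+\tfrac12\log n+o(1)\bigr).\]
Lemma \ref{lem:extend} finishes the proof.
\end{proof}

\subsection{The Prime $N$}

Fix $\fq$. Let $e_J$ be the projector onto the $\chi$-eigenspace of $J$, and let $T=e_J\mathsf t$ act on each $S_j$. Write $\Theta_\pm$ for two lifts which use $\varphi_\pm$ at $\fq$ and agree elsewhere.

\begin{lem}\label{lem:hecke}
The operator $T$ is invertible, with $T^{-1}\doteq e_J\mathsf t^{-1}$. Moreover, $\Theta_-\doteq T\Theta_+\doteq\Theta_+T$.
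\end{lem}
\begin{proof}
Modulo $\fq$, the groups $J$ and $J^-=\mathsf t^{-1}J\mathsf t$ are opposite parabolic subgroups. Since $\chi\ne1$, the representation of the finite linear group induced from $(J,\chi)$ is irreducible. So $e_Je_{J^-}e_J$ is a multiple of $e_J$. Evaluating at the identity shows that the multiple is a power of $N$. This gives the first claim.

The function $\varphi_-$ is supported on $\Hom(\Lambda_j,\Lambda_{j+1}^+)$, where it equals $\chi(a)$ if $xb\equiv ab/N$ modulo $\Lambda_{j+1}$. Up to $\doteq$, the function $\varphi_+(\mathsf t^{-1}x)$ is the restriction of $\varphi_-$ to the set where this congruence holds modulo $N\Lambda_{j+1}^+$. The target group $J$ permutes transitively the classes of $\Lambda_{j+1}^+/N\Lambda_{j+1}^+$ outside $\Lambda_{j+1}$. Applying $e_J$ therefore gives a multiple of $\varphi_-$, and $T\Theta_+\doteq\Theta_-$.

Similarly, $\varphi_+(x\mathsf t^{-1})$ is the restriction of $\varphi_-$ to the set where the linear form $\Lambda_j\to\Lambda_{j+1}^+/\Lambda_{j+1}$ kills $\mathsf t^{-1}\Lambda_j$. The source group $J$ permutes transitively the linear forms that do not kill $b$. Hence $\Theta_+T\doteq\Theta_-$.
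\end{proof}

\begin{lem}\label{lem:det}
We have $\dim S_0\ge\frac12M_kN^{(k-1)f}$. If $\iota\sigma$ induces $\fq$ (resp.\ $\bar\fq$), then every exterior power of $T^{-1}$ (resp.\ $T$) on $S_0$ has $\iota$-norm at most $N^{3w\dim S_0/k}$.
\end{lem}
\begin{proof}
The double cosets for $S_0$ classify unimodular lattices with a line modulo each $\fq$. The automorphism group of a lattice has order prime to $N$, since $N>2fk+1$. So it embeds in $\GL_k(\mc O_E/\fq)$, and has order at most $2^f$. A nonscalar automorphism fixes a proportion at most $(3/N)^f$ of the tuples of lines. Hence all but a proportion $O((12/N)^f)$ of the double cosets have stabilizer $\mu(E)$. By our choice of $w$, each of these contributes a full copy of $\Pol_0$. This proves the first claim.

Define $\|\cdot\|^+_\iota$ using $\Lambda_j^+$ in place of $\Lambda_j$. By the formulas for $T$ and $T^{-1}$,
\begin{equation}\label{eq:isometry}
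\|TP\|_\iota^+/\|P\|_\iota\text{ is negligible for all }P\ne0.
\end{equation}
We have $\|\cdot\|^+_\iota\ge\|\cdot\|_\iota$ at $\fq$, and the reverse inequality at $\bar\fq$. So it suffices to bound the ratio of the two norms on $\det S_0$. On a monomial this ratio is $N^i$, where $i\le w$ is the exponent of the last variable. The mean of $i$ over all monomials is $w/k$, and the lemma follows.
\end{proof}

\section{Bessel Periods}\label{sec:periods}

\subsection{A Second Chain}

For $0\le j<m$ put $\ell=m-1-j$. With $\mathbb H$ the hyperbolic plane and $(z,z)=-N$, set
\[Y_j=\begin{cases}X_j\oplus Ez\oplus\mathbb H^{(\ell-1)/2}&j\text{ even},\\X_j\oplus\mathbb H^{\ell/2}&j\text{ odd}.\end{cases}\]
Let $e_0,e_1,\dots$ consist of one isotropic vector from each plane, followed by $z$ if $j$ is even.

We define a unimodular lattice $L_j\subset Y_j$ with $L_j\cap Ee_i=\fa^{\ell-i}\bar\fa^{-i-1}e_i$. It is the direct sum of $\Lambda_j$, these modules, and their duals in the hyperbolic planes, with one change when $j$ is even. At each $\fq$ we adjoin $(z+b)/N$, and at $\bar\fq$ we take the dual lattice. Put $L_m=\Lambda_m\cap Y_m$. Let $G_j=U(Y_j)$, and let $K_j\subset G_j(\A_\fin)$ be the stabilizer of $L_j$.

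Let $R_j=U(X_j)\ltimes\mc N_j$, where $\mc N_j$ is the unipotent radical of the stabilizer of the flag spanned by the isotropic $e_i$. The group $\mc N_j$ is a product of Heisenberg groups $\mc N(e_i)$. The group $\mc N(e_i)$ is generated by the exponentials of the maps
\[x\mapsto(x,e_i)y-(x,y)e_i,\]
with $y$ orthogonal to the first $i+1$ planes. Whenever $e_{i+1}$ is defined, we give this element the character value
\begin{equation}\label{eq:char}
\psi\bigl(\Tr_{E/\Q}\delta(y,e_{i+1})\bigr),
\end{equation}
with the sign convention of the mixed models below. Call the resulting character $\psi_j$.

If $j$ is odd, the last Heisenberg group acts instead on $\omega^z_j=\omega_{Ez,X_j}$. We let $U(X_j)$ act on $\omega_j^z$ so as to fix the vacuum, with an unramified splitting at all finite places. For $y\in\prod_\fq\Lambda_j/\fq\Lambda_j$, let $\varphi^z_y\in\omega^z_{j,\fin}$ be $1_{y+N\Lambda_j}$ at each $\fq$. Elsewhere it is the vector $\varphi^0$ for the lattices $L_{j-1}\cap Ez$ and $\Lambda_j$.

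Fix $P\in S_0\otimes\C$. If $y=xb$ with $x\in\prod_\fq\GL(\Lambda_{j,\fq})$, put $P_{j,y}=xP_j$. Put $P_{j,y}=0$ if a component of $y$ is zero. A \emph{test function} on $R_j(\A)$ is defined as follows.
\begin{itemize}
\item For even $j$, it is $\psi_j$ times a coordinate of $P_j$.
\item For odd $j$, it is a finite sum of functions
\[r\mapsto\psi_j(r)\sum_y\lambda(g_\infty^{-1}P_{j,y}(g_\fin))\,\theta\bigl(r(\varphi_\infty\otimes\varphi^z_y)\bigr),\]
where $g$ is the image of $r$ in $U(X_j)$.
\end{itemize}

The proof of the next lemma constructs maps from $\omega_{Y_j,Y_{j+1}}$ to $\omega_{X_j,X_{j+1}}\otimes\omega^z_{j+1}$ for even $j$, and from $\omega_{Y_j,Y_{j+1}}\otimes\omega_j^z$ to $\omega_{X_j,X_{j+1}}$ for odd $j$. We choose the splittings of $G_j\times G_{j+1}$ that make these maps equivariant for the definite groups. Then $K_j\times K_{j+1}$ fixes $\varphi^0$, and the unitary groups of the positive parts of $Y_j$ and $Y_{j+1}$ fix the vacuum.

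For odd $j$, the rational points may act on the theta functional of $\omega^z_j$ by a unitary character of the determinant. Automorphic forms on $G_j$ are then understood to carry the same multiplier. This is a twist by an adelic character of the determinant, and it affects none of the results quoted below.

The following unfolding is of a standard type; compare \cite{GZ14}. We need its support.

\begin{lem}\label{lem:unfold}
Let $\mathbf P$ be a test function on $R_j(\A)$ and let $\varphi=\varphi_\infty\otimes\varphi^0$. If $j\le m-2$, then
\[\int_{[R_j]}\theta(\omega(r,h)\varphi)\mathbf P(r)\,dr=\sum_{\gamma\in R_{j+1}(F)\backslash G_{j+1}(F)}W(\gamma h).\]
Here $W$ is right $K_{j+1}$-invariant and supported on $R_{j+1}(\A)G_{j+1,\infty}K_{j+1}$, and $r\mapsto W(rh)$ is a test function for each $h\in G_{j+1,\infty}$. If $j=m-1$, the integral is the restriction to $G_m$ of a coordinate of $P_m$.
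\end{lem}
\begin{proof}
We drop the index $j$, use primes for the index $j+1$, and argue by induction on $\ell$ with $X$ and $X'$ fixed. Let $Y^\flat$ be the complement of the first hyperbolic plane.

In the mixed model for $e_0$, a vector $\varphi$ is a Schwartz function on $Y'(\A)$ with values in $\omega_{Y^\flat,Y'}$, and $\theta(\varphi)=\sum_{x\in Y'}\theta(\varphi(x))$. The center of $\mc N(e_0)$ acts on $\varphi(x)$ by the character attached to $(x,x)$. The element indexed by $y$ acts by the Heisenberg operator of $x\otimes(\cdot,y)$. There is a similar model for $e'_0$.

Suppose that $\ell\ge3$. Integration over the center leaves the isotropic $x$, and the term $x=0$ vanishes because $\psi_j$ is nontrivial. The other terms form the $G'(F)$-orbit of $e_0'$. Expand
\[\theta(\varphi(e'_0))=\sum_{x'\in Y^\flat}\theta(\varphi(e_0',x')).\]
The group $\mc N(e_0)$ acts on the term $x'$ by the inverse of the character \eqref{eq:char}, with $x'$ in place of $e_1$. So only $x'=e_1$ survives. We are left with the same integral for the pair $(Y^\flat,Y'^\flat)$ and the vector $(\omega(h)\varphi)(e'_0,e_1)$. The group $\mc N(e'_0)$ acts on this vector by the Heisenberg operators of $y'\otimes(\cdot,e_1)$. For $\ell\ge4$ this becomes the character $\psi_{j+1}$ at the next stage. For $\ell=3$ it is the action on $\omega^z_{j+1}$.

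For the support, write $h_\fin L'\cap Ee_0'=\mathfrak be'_0$. The vector vanishes unless
\[\fa^{\ell}\bar\fa^{-1}e_0'\subset\fa\,h_\fin L'\qquad\text{and}\qquad\mathfrak be_1\subset\bar\fa L.\]
These conditions are the two inclusions in $\mathfrak b=\fa^{\ell-1}\bar\fa^{-1}$. By Witt's theorem for unimodular lattices, $h_\fin$ then lies in $\operatorname{Stab}(e_0')K'$. At $h_\fin=1$ the finite part of the vector is again $\varphi^0$. This completes the inductive step.

Suppose that $\ell=1$. Then $\omega_{Y,X'}=\omega_{X,X'}\otimes\omega^z_{j+1}$, and at $\fq$ we have
\[\varphi^0=\sum_y1[x\in\mc M,\ xb\equiv-y]\otimes1_{y+N\Lambda'}.\]
The kernel for $y=0$ is $J$-invariant, so it kills $P_j$. The kernel for $y=b$ acts on $P_j$ as a multiple of $\varphi_+$, and the other kernels are its translates. So we obtain a test function.

Suppose that $\ell=2$. Integration over the center leaves the $x$ of norm $-N$, which form the orbit of $z$. We have $\omega_{X,Y'}=\omega_{X,X'}\otimes\omega_{X,Ez}$. Integration over the rest of $\mc N(e_0)$ pairs the last factor with its contragredient $\omega_j^z$.

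Away from $N$, the vector $h^{-1}z$ must generate a unimodular summand as $z$ does, so $h\in U(X')K'$ there. At $N$ it must be integral. If it is imprimitive at $\fq$ or $\bar\fq$, then $hL'$ splits along $X'\oplus Ez$ at that place. We then pair $\sum_yP_{j,y}\otimes\varphi^z_y$ with a $\GL(\Lambda_\fq)$-invariant vector, and get zero because $\chi\ne1$. So we may take $h_\fin=1$. At $\fq$,
\[\varphi^0=\sum_\xi1_{\mc M+b\otimes\xi/N}\otimes1_{\xi/N+\Lambda^*}.\]
The pairing is a Fourier transform, so $P_{j,y}$ is lifted by the kernel
\[\sum_\xi\psi_\fq(\xi(y)/N)1_{\mc M+b\otimes\xi/N}.\]
All nonzero $y$ give the same lift. For $y=b$, averaging over $J$ turns this kernel into a multiple of $\varphi_-$. We obtain a coordinate of $P_{j+1}$.

Finally let $\ell=0$. Since $\varpi b$ has norm $N$, taking adjoints identifies $\omega^z_{m-1}$ with $\omega_{X,Eb}$. Hence $\omega_{X,Y_m}\otimes\omega^z_{m-1}=\omega_{X,X_m}$. This matches the lattices away from $N$. At $\fq$ it is again a Fourier transform, and gives the same kernels as for $\ell=2$.
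\end{proof}

\subsection{Lifting Cusp Forms}

We describe a discrete series of $U(p,q)$, with Harish-Chandra parameter $(\lambda_i)$, by its \emph{labels} $\frac12(p-q+1)-\lambda_i$. A label has sign $+$ or $-$ according as it belongs to $U(p)$ or to $U(q)$. For $j<m$, let $\Pi_j$ have the labels
\[1,2,\dots,n_j\ \text{ with sign }+,\qquad n_i\ \text{ with sign }(-1)^{i-j}\quad(j<i<m).\]
Let $\Pi_m$ be the trivial representation, whose labels are $1,\dots,n_m-1$.

We use the following case of a theorem of Li \cite{Li90}, stated for our splittings. Consider the lift from $U(p,q)$ to $U(p',q')$, where the rank increases by $d$. Let $I$ be the set of $d$ consecutive integers centered at $\frac12(p-q+p'-q'+1)$, and suppose that no label lies in $I$. Reverse the signs of the labels above $I$, and insert $I$ with sign $+$. If this gives signature $(p',q')$, then the resulting discrete series is the theta lift, and the integral of matrix coefficients defining the lift is nonzero.

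For $(Y_j,Y_{j+1})$ we have $I=\{n_j+1,\dots,n_{j+1}-1\}$. So $\Pi_j$ lifts to $\Pi_{j+1}$.

\begin{prop}\label{prop:period}
Let $\Xi$ be a $K_0$-invariant cusp form on $G_0$, of type $\Pi_0$ at every real place. If $\int_{[R_0]}\Xi\overline{\mathbf P}\ne0$ for some test function $\mathbf P$, then $\mc RP\ne0$.
\end{prop}
\begin{proof}
We construct inductively a $K_j$-invariant cusp form $\Xi_j$ of type $\Pi_j$, with a nonzero period against a test function. At each stage we may assume that $\Xi_j$ lies in an irreducible representation and is finite under a maximal compact subgroup.

Put $d=\dim Y_{j+1}-\dim Y_j=\kappa(2j+1)-1$. This exceeds the Witt index of $Y_{j+1}$. So the doubled theta integral converges, and the Siegel--Weil formula holds \cite{Wei65,Ich07}. The lifts of $\Xi_j$ by the vectors $\varphi_\infty\otimes\varphi^0$ are therefore square integrable. They have type $\Pi_{j+1}$, so they are cuspidal \cite{Wal84}.

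By the Rallis inner product formula (see \cite{Li92}), a lift followed by the adjoint of a lift acts on $\Xi_j$ by the product of the local doubling integrals. At a finite place this is the standard $L$-factor at $(d+1)/2$, divided by abelian factors.

The Satake parameters of $\Xi_0$ have exponents at most $\frac12\dim Y_0$. Each lift adds parameters with exponents at most $(d-1)/2$ \cite{Kud86,Min08}, and $d$ increases by $2\kappa$ at each step. So the Euler product converges absolutely and is nonzero. The real integrals are nonzero by Li's theorem. Hence $\Xi_j$ is a sum of adjoint lifts
\[g\mapsto\int_{[G_{j+1}]}\Xi'(h)\,\overline{\theta(\omega(g,h)\varphi_\infty\otimes\varphi^0)}\,dh,\]
with each $\Xi'$ a spherical vector in the lifted representation. One of these has a nonzero period. We insert Lemma \ref{lem:unfold} and unfold, which is allowed because $\Xi'$ decreases rapidly. We find a $G_{j+1,\infty}$-translate of $\Xi'$ with a nonzero period.

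At the last step we obtain a form on $G_m$, trivial at infinity, which pairs nontrivially with a coordinate of $P_m$. The only $G_{m,\infty}$-invariant linear form on $\Pol_m$ is evaluation at $b$, up to scaling. So $\mc RP\ne0$.
\end{proof}

\section{Bessel Functions at the Real Places}\label{sec:real}

Fix $\tau\in\Phi$. In this section $Y,G,R,\Pi$ denote $Y_0,G_0,R_0,\Pi_0$ at $\tau$, and $r=\dim Y=k+m-1$. We choose a positive majorant $|\cdot|$ on $Y$ that respects its decomposition. Its stabilizer is a maximal compact subgroup $K$.

Let $v$ be a unit vector in the minimal $K$-type of $\Pi$. The formal degree $\mathsf d$ of $\Pi$ is given by Weyl's dimension formula, applied to its labels $l_1<\dots<l_r$:
\begin{equation}\label{eq:degree}
\mathsf d=\prod_{i<i'}(l_{i'}-l_i)\Big/\prod_{i=1}^r(i-1)!.
\end{equation}

\begin{lem}\label{lem:decay}
We have $|\langle gv,v\rangle|\le\kappa^{O(mk)}(\cosh\log\|g\|)^{-\kappa/2}$.
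\end{lem}
\begin{proof}
Order an orthonormal basis by the labels, and let $\det_i$ be the $i$-th leading principal minor. Let $X$ be a noncompact Lie algebra element, so that $e^X$ is positive definite. Flensted-Jensen's formula \cite[Sec.~7]{FJ80} (see also \cite{Li90}) describes the compression of $\Pi(e^X)$ to the minimal $K$-type. It is the dimension of that type times an average of rank one projections, with weights
\[\prod_{i<r}\det\nolimits_i(e^{X'})^{-(l_{i+1}-l_i+1)},\]
where $X'$ runs over the $K$-conjugates of $X$. The dimension is $\kappa^{O(mk)}$.

The matrix $X'$ has zero diagonal, so each minor is at least $1$ by concavity of the logarithm. The matrices $e^{X'}$ and $e^{-X'}$ are conjugate by a diagonal matrix of signs. By Jacobi's identity, each leading minor therefore equals the complementary trailing minor.

Cut the matrix at $i=k,\dots,r-1$, where the exponents exceed $\kappa$ in absolute value. By Koteljanskii's inequality, the product of the determinants of the diagonal blocks is at most $\prod_{k\le i<r}\det_i^2$. These blocks are also diagonal blocks of $\cosh X'\ge1$. So their product is at least $1+\operatorname{tr}(\cosh X'-1)\ge\cosh\|X\|$.
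\end{proof}

Both $\mathsf d$ and the volume of $\{\|g\|\le2\}$ are at most $\kappa^{O(mk)}$, and the volume of $\{\|g\|\le x\}$ grows like $x^{O(mk)}$. With $\varepsilon^2=m^2k/\kappa$, the lemma gives
\begin{equation}\label{eq:tails}
\mathsf d\int_{\|g\|>e^\varepsilon}|\langle gv,v\rangle|^2\|g\|^2\,dg\le\frac12,\qquad\mathsf d\int_{\|g\|>2}|\langle gv,v\rangle|\,dg\le e^{-\kappa/20}.
\end{equation}

Put $w_\sigma=w$, and $w_\tau=0$ for $\tau\ne\sigma$. Let $\Upsilon$ be the representation $\operatorname{Sym}^{w_\tau}X_0\otimes\psi_0$ of $R$. For $g\in R\backslash G$ and $0\le i<m/2$, let $h_i(g)$ be the distance from $g^{-1}e_i$ to the span of the earlier vectors $g^{-1}e_{i'}$.

\begin{prop}\label{prop:bessel}
The representation $\Pi$ embeds isometrically in $L^2(R\backslash G,\Upsilon)$. The image $W$ of $v$ satisfies
\begin{align*}
\int h_0^2|W|^2&\le m^{O(1)}(\kappa+w_\tau)\frac{N(2\pi|\tau\delta|)^{m-2}}{n_1\cdots n_{m-1}},\\
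\int(h_{i+1}/h_i)^2|W|^2&\le m^{O(1)}\kappa^2.
\end{align*}
\end{prop}
\begin{proof}
\emph{Existence.} We use the local Gan--Gross--Prasad conjecture \cite{GGP12}, proved in this case by Xue \cite{Xue23}. For given discrete parameters, exactly one relevant pair of representations has a Bessel functional. In that pair, two consecutive parameters of one group have the same sign exactly when an odd number of parameters of the other group lie between them.

On the scale of the labels of $\Pi$, the parameters of $\operatorname{Sym}^{w_\tau}X_0$ are $\frac12-w_\tau,\frac32,\dots,k-\frac12$. The rule gives our signs, up to an overall sign for each group. These two signs are forced by $(z,z)<0$. So there is a nonzero $R$-map $B\colon\Pi^\infty\to\Upsilon$.

By \cite[Thm.~7.2.1]{BP20}, we can take $B$ to be an integral of a matrix coefficient over $R$. By Lemma \ref{lem:decay} and its derivatives, the functions $W_x(g)=B(gx)$ and $h_0W_x$ are square integrable for $K$-finite $x$. We scale $B$ so that $x\mapsto W_x$ is an isometry.

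\emph{The ratios.} Fix $g$. By the Iwasawa decomposition there is $X\in\Lie\mc N_0$ such that $g^{-1}Xg$ has norm $1$ and $|d\psi_0(X)|\gg h_{i+1}(g)/h_i(g)$. So $(h_{i+1}/h_i)^2|W|^2\ll\sum_a|W_{X_av}|^2$, for an orthonormal basis $(X_a)$ of $\Lie G$. The Casimir eigenvalues of $G$ and $K$ give $\sum\|X_av\|^2\le m^{O(1)}\kappa^2$.

\emph{Tensoring with $Y$.} After complex conjugation we may assume that the parameter of $\Pi$ is $(l_i-k/2)$. By the translation principle, $\Pi\otimes Y=\bigoplus_{i=0}^{m-1}\Pi^{(i)}$. Here $\Pi^{(i)}$ is the discrete series in which the label $n_i$ is raised by $1$. The other shifts meet a compact wall and give zero. In terms of matrix units, the operator $\mc C=\sum E_{ab}\otimes E_{ba}$ acts on $\Pi^{(i)}$ by $n_i+C_0$, where $C_0=O(r)$ does not depend on $i$.

The tensor product Hermitian form is definite on each summand. Let $(y_a)$ be an orthonormal basis with $(y_a,y_a)=\pm1$, and let $x_{a,i}$ be the component of $v\otimes y_a$ in $\Pi^{(i)}$. Let $\mathsf d_i$ be the formal degree of $\Pi^{(i)}$, so that $\frac12\le\mathsf d_i/\mathsf d\le2k$.

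The partial trace over $Y$ of a polynomial in $\mc C$ is central. It can thus be computed in the finite-dimensional representation with the same infinitesimal character. This gives
\[\sum_a(y_a,y_a)\langle x_{a,i},x_{a,i}\rangle=\mathsf d_i/\mathsf d.\]
On the other hand, Schur orthogonality and \eqref{eq:tails} give
\[\sum_i\frac1{\mathsf d_i}\Bigl(\sum_a|\langle x_{a,i},x_{a,i}\rangle|\Bigr)^2=\sum_{a,b}\int_G|\langle gv,v\rangle(gy_a,y_b)|^2dg\ll\frac r{\mathsf d}.\]

Consider the equivariant map $x\otimes y\mapsto W_x(g)(gy,e_0)$. On $\Pi^{(i)}$, the pullback of the $L^2$-product is a real multiple of the tensor product form. Write this multiple as $\varrho_i\mathsf d/\mathsf d_i$. The last display shows that
\begin{equation}\label{eq:moment}
\int h_0^2|W|^2\le m^{O(1)}\max_i|\varrho_i|.
\end{equation}
Let $B_j$ be the $R$-map $(B\otimes(\cdot,e_0))\circ\mc C^j$ on $\Pi^\infty\otimes Y$. Since $\sum_a(y_a,y_a)(e_0,gy_a)gy_a=e_0$, we also have
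\begin{equation}\label{eq:residues}
\sum_i\varrho_i(n_i+C_0)^j=\int\langle B_j(gv\otimes e_0),W(g)\rangle\,dg.
\end{equation}

\emph{Computing the $\varrho_i$.} We now use a different basis. It consists of a basis of $X_0$ and the string $e_0^*,e_1^*,\dots,z,\dots,e_1,e_0$, where the $e_i^*$ are the dual isotropic vectors. Give the string the depths $0,\dots,m-2$, and give $X_0$ the depth of $z$.

If $a$ is deeper than $b$, then $E_{ab}$ lies in the complexified Lie algebra of $\mc N_0$. The number $d\psi_0(E_{ab})$ vanishes unless $a$ follows $b$ in the string. By \eqref{eq:char}, the product $C_1$ of the $m-2$ nonzero values satisfies $|C_1|=N(2\pi|\tau\delta|)^{m-2}$.

Write $B_j^a$ for the component of $B_j$ at the basis vector $a$. Then $B_{j+1}^a=\sum_bB_j^b\circ E_{ab}$. When $a$ is deeper than $b$, equivariance gives
\[B_j^b\circ E_{ab}=d\psi_0(E_{ab})B_j^b-B_j^a.\]
By induction, $B_j^a=0$ in depth greater than $j$. In depth $j$ it vanishes off the string, and on the string it is $B$ times the product of the first $j$ values of $d\psi_0$. In depth $j-1$, each step adds a term $B\circ(E_{aa}+O(r))$, multiplied by the corresponding product. Thus
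\[B_j^{e_0}=0\ \ (j<m-2),\qquad B_{m-2}^{e_0}=C_1B,\qquad B_{m-1}^{e_0}=C_1B\circ\Bigl(\sum_aE_{aa}+O(mr)\Bigr),\]
where the last sum is over the string. That sum is the identity of $Y$ minus the identity of $X_0$. It acts on $B$ by a scalar of size $O(w_\tau+\kappa m^3)$.

Solving \eqref{eq:residues} for $0\le j\le m-1$ by Lagrange interpolation, we find
\[|\varrho_i|\ll|C_1|(w_\tau+\kappa m^3)\Big/\prod_{j\ne i}|n_i-n_j|.\]
Finally, for $0\le i\le m-1$,
\[\prod_{j\ne i}|i^2-j^2|\ge\tfrac12(m-1+i)!\,(m-1-i)!\ge\tfrac12((m-1)!)^2.\]
So the denominator is $\gg n_1\cdots n_{m-1}$, and \eqref{eq:moment} finishes the proof.
\end{proof}

\section{Poincar\'e Series}\label{sec:poincare}

We now write $Y,L,G,R$ for the global objects $Y_0,L_0,G_0,R_0$. The aim of this section is the following theorem.

\begin{thm}\label{thm:rank}
For large $m$, the map $\mc R$ has rank at least $\frac12\dim S_0$.
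\end{thm}

\subsection{Lattices with Two Short Lines}

An element $g\in G(\A)$ defines the lattice $g_\fin L$ and the norms $|g_\tau^{-1}\cdot|$. Let $\Ht_g$ be the resulting absolute multiplicative height on subquotients of $Y$. The height of a direct sum is at most the product of the heights, and self-duality gives $\Ht_g(Y/V^\perp)=\Ht_g(V)^{-1}$.

Let $W_\infty$ be the product of the functions of Proposition \ref{prop:bessel}, so that $|W_\infty|^2$ is a probability density on $R_\infty\backslash G_\infty$. For $g\in R(\A_\fin)G_\infty K_0$ we have
\[\Ht_g(Ee_0)^{2f}=\operatorname{Nm}(\fa)^{m-2}\prod_\tau h_0(g_\tau)^2,\qquad\operatorname{Nm}(\fa)^{-1}=\rd^f\prod_\tau|\tau\delta|.\]
We apply Markov's inequality and the inequality of arithmetic and geometric means, using \eqref{eq:N} and $w^{1/f}\le2$. We obtain a compact set $\Omega\subset R_\infty\backslash G_\infty$ of probability $1-o(1)$ on which
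\[\Ht_g(Ee_0)\le\eta,\qquad\eta^2=\frac{m^{O(1)}}{\kappa\,\rd},\]
and on which $h_0\le\kappa^{O(m)}$ and $h_{i+1}/h_i\le\kappa^2$ at every real place.

The last $h_i$ is at least $\sqrt N$, so $|\log h_i|\ll m\log\kappa$ for all $i$. Filter $Y$ by the isotropic flag and its orthogonal complements. The middle lattice lies in $N^{-1}$ times an integral lattice for the positive definite majorant of $X_0\oplus Ez$, and its metrics are distorted by at most twice the last $h_i$. Hence for $g\in R(\A)\Omega K_0$, every line in $Y$ has height at least $\kappa^{-Cm}$, for a constant $C$. We call any $g$ with this property \emph{thick}.

Let $n(g)$ be the number of $\gamma\in G(F)$ which preserve $g_\fin L$ and satisfy $\|g_\tau^{-1}\gamma g_\tau\|\le e^{2\varepsilon}$ for all $\tau$. Let $n'(g)$ be the number of pairs of distinct lines of height at most $2\eta$.

\begin{lem}\label{lem:count}
We have
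\[\int_{g\in[G]\text{ thick}}n(g)n'(g)\,dg\le M_r\Bigl(\frac{m^{O(1)}}{\kappa^2\rd^4}\Bigr)^{kf}.\]
\end{lem}
\begin{proof}
Factors of size $\kappa^{O(m^4f)}$ are at most $2^{kf}$, so we may ignore them.

\emph{Reduction to unipotent elements.} Suppose that two elements counted by $n(g)$ agree modulo $\fq$, and let $\gamma$ be their ratio. Its eigenvalues are algebraic integers of degree at most $2fr$, with all conjugates bounded by $e^{4\varepsilon}$. As $\varepsilon=o((fr)^{-3})$, they are roots of unity \cite{BM71}. They are congruent to $1$ above $N$, so $\gamma$ is unipotent. Since $|\GL_r(\mc O_E/\fq)|\le2^f$, it suffices to count such $\gamma$.

Put $M=\gamma-1$. Its rank is at most $m$, because $Y$ has negative index $m/2$. Schur's triangular form gives $\|M\|_{\rm HS}^2=\|\gamma\|_{\rm HS}^2-r$, and the singular values of $\gamma$ come in inverse pairs. So $M$ has norm at most $\varepsilon'=m^{O(1)}\kappa^{-1/2}$ at each real place. Since $M$ is integral and $\ker M=(\im M)^\perp$, the product formula gives
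\[\Ht_g(\im M)^2\le\varepsilon'^{\operatorname{rank}M}.\]

\emph{A subspace of small height.} Let $V_0$ be the plane spanned by the two lines. Put $V=V_0+\im M$ and $\nu=\dim V\le m+2$. We claim that
\begin{equation}\label{eq:small}
\Ht_g(V)^2\le m^{O(1)}\kappa^{-2}\rd^{\min(\nu,4)-4}.
\end{equation}
We distinguish cases.
\begin{itemize}
\item If $V=V_0$ or $V_0\cap\im M=0$, then $\Ht_g(V)\le4\eta^2$.
\item If $\nu\ge3$ and $V_0\cap\im M$ is a line, then $\Ht_g(V)\le2\varepsilon'\eta$.
\item If $V=\im M$ and $\nu\ge4$, then $\Ht_g(V)\le\varepsilon'^2$.
\item If $V=\im M$ and $\nu=3$, the map $M\colon Y\to V/V_0$ has kernel $V_1^\perp$ for a line $V_1\subset V$, and $\Ht_g(V_1)\Ht_g(V/V_0)\le\varepsilon'$. When $V_1\subset V_0$, we have $\Ht_g(V_0)\le2\eta\Ht_g(V_1)$, and so $\Ht_g(V)\le2\varepsilon'\eta$. Otherwise $\Ht_g(V/V_0)\le\Ht_g(V_1)$, and so $\Ht_g(V)\le4\eta^2$.
\end{itemize}
This proves the claim.

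By thickness, self-duality and transference \cite{Ban93}, the space $Y$ has a basis of lattice vectors of length at most $\kappa^{O(m)}$. The map $M$ kills $V^\perp$, so it is determined by the images in $V$ of $\nu$ of these vectors. Each short line contains a nonzero lattice vector of length at most $\kappa$. So a given $V$ arises from at most $\kappa^{O(m^3f)}$ choices of $M$ and of the two lines.

\emph{The mean number of subspaces.} By Minkowski's second theorem, $V$ has a basis $x=(x_1,\dots,x_\nu)$ of lattice vectors of length at most $\kappa^{O(m^2)}$. Their span has index $I\le\kappa^{O(m^3f)}$ in $V\cap g_\fin L$. There are at most $\kappa^{O(m^4f)}$ possibilities for the Gram matrix of $x$ and for this overlattice of $\mc O_E^\nu$. Fix one of each.

By the Siegel--Weil mean value formula \cite{Wei65}, the mean number of such tuples $x$ is their adelic volume, for the self-dual measure on the fiber of the Gram map. We bound this volume in three parts.

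The normalization of measures contributes $\rd^{-\nu rf+\nu^2f/2}$.

The finite places contribute $I^{-(r-\nu)}$ times a product of representation densities for a unimodular lattice. By its Fourier expansion, each density is at most the Siegel series $\sum_\beta\operatorname{den}(\beta)^{-r}$. Here $\beta$ runs over Hermitian $\nu\times\nu$ matrices modulo integral ones, and $\operatorname{den}$ is the norm of the product of the denominators of the elementary divisors. As $r$ is much larger than $\nu$, the product of these series is at most $\zeta_F(2)\le2^f$.

At a real place, write $x=x_++x_-$ in positive and negative parts, of ranks $r_+=r-m/2$ and $m/2$. The pushforward of $dx_+$ under $x_+\mapsto x_+^*x_+$ has density at most $e^{O(\nu r)}\det(x_+^*x_+)^{r_+-\nu}$. The product of these determinants over the real places is at most $I\Ht_g(V)^{2f}$. The variables $x_-$ range over a set of volume at most $\kappa^{O(m^4f)}$.

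The powers of $I$ have product at most $1$. By \eqref{eq:small}, what remains is at most
\[\bigl(e^{O(\nu)}m^{O(1)}\kappa^{-2}\rd^{\min(\nu,4)-4-\nu}\bigr)^{kf}.\]
Summing over $\nu$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}

For $P\in S_0\otimes\C$, define a function on $R(F)\backslash G(\A)/K_0$, supported on $R(\A)G_\infty K_0$, by
\[W_P(ngg')=\psi_0(n)\,W_\infty(g')\bigl(g_\infty^{-1}P(g_\fin)\bigr),\]
for $n\in\mc N_0(\A)$, $g\in U(X_0)(\A)$ and $g'\in G_\infty$. It is well defined, since $\psi_0$ is trivial on $\mc N_0\cap K_0$ and $U(X_0)\cap K_0$ fixes $b$ modulo each $\fq$. It is also invariant under the central subgroup $\mu(E)$, because the exponent of the central character of $\Pi_0$ is divisible by $|\mu(E_0)|$.

Let $Q$ be the stabilizer of the line $Ee_0$, and put $\mc H=L^2(Q(F)\backslash G(\A)/K_0)$. Set
\[\Psi_P(g)=\sum_{\gamma\in\mu(E)R(F)\backslash Q(F)}W_P(\gamma g).\]
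The terms are indexed by strings $(e_0,e_1,\dots,z)$, each vector taken modulo the earlier ones. Rescale each string so that it begins with $e_0$. Parseval's formula, applied in turn on $[\mc N(e_0)],[\mc N(e_1)],\dots$, shows that terms with different rescaled strings are orthogonal. Two terms with the same rescaled string differ by a scalar of norm $1$ which is not a unit. They have disjoint supports.

So this summation multiplies $L^2$-norms by a constant, and in particular it converges in $\mc H$. We give $S_0\otimes\C$ the inner product for which $P\mapsto\Psi_P$ is an isometry. Let $\Psi'_P$ be the same sum with $W_\infty$ replaced by $1_\Omega W_\infty$. By Schur orthogonality on $U(X_0)_\infty$,
\[\|\Psi_P-\Psi'_P\|=o(\|P\|).\]

The function $\Psi'_P$ is supported on the thick $g$ with $\Ht_g(Ee_0)\le\eta$. Let $\mc B\subset Q(F)\backslash G(\A)$ be the set of those $g$ which also have a second line of height at most $2\eta$.

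\emph{Most $\Psi_P$ are small on $\mc B$.} Let $\mc U\subset G_\infty$ be the set where all $\|h_\tau\|\le e^\varepsilon$. Write $\mathsf c(h)=\prod_\tau\langle h_\tau v,v\rangle$. The minimal $K$-type has multiplicity one, so
\[\Psi_P(g)\int_{\mc U}|\mathsf c|^2=\int_{\mc U}\Psi_P(gh)\overline{\mathsf c(h)}\,dh.\]
By \eqref{eq:tails} and the Cauchy--Schwarz inequality, $|\Psi_P(g)|^2\le(2\mathsf d)^fn(g)\|P\|^2$. Therefore, summing over an orthonormal basis and using Lemma \ref{lem:count},
\[\sum_P\|1_{\mc B}\Psi_P\|^2\le\mathsf d^fM_r\bigl(m^{O(1)}\kappa^{-2}\rd^{-4}\bigr)^{kf}.\]
By \eqref{eq:mass}, \eqref{eq:degree}, \eqref{eq:N} and Lemma \ref{lem:det},
\[\mathsf d^fM_r\le M_k\Bigl(2\prod_{j=1}^{m-1}cn_j\Bigr)^{kf}\le\bigl(O(1)\kappa^2\rd^2\bigr)^{kf}\dim S_0.\]
Since $\rd$ exceeds every fixed power of $m$, the sum is $o(\dim S_0)$. Hence there is a subspace of dimension at least $\frac12\dim S_0$ on which $\|1_{\mc B}\Psi_P\|=o(\|P\|)$. It remains to show that $\mc R$ is injective on this subspace.

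\emph{Construction of a cusp form.} Take a unit vector $P$ in the subspace, and put $\Psi''=(1-1_{\mc B})\Psi'_P$. Then $\|\Psi''-\Psi_P\|=o(1)$. Let $\Sigma$ denote summation over $Q(F)\backslash G(F)$. Let $\mc Z$ be right convolution with the integrable function $\mathsf d^f\bar{\mathsf c}$. In any unitary representation, $\mc Z$ is the orthogonal projection onto the images of $\bigotimes_\tau v$. In particular, $\mc Z\Psi_P=\Psi_P$.

Put $\Xi=\mc Z\Sigma\Psi''$. This is a square integrable, $K_0$-invariant automorphic form of type $\Pi_0$. It is cuspidal by \cite{Wal84}.

If all $\|h_\tau\|\le2$, then translation by $h$ changes the heights of lines by a factor at most $2$. By the definition of $\mc B$, only the identity coset contributes when we unfold. So
\[\langle h\Sigma\Psi'',\Sigma\Psi'_P\rangle=\langle h\Psi'',\Psi'_P\rangle_{\mc H}.\]
For other $h$, both sides are at most $\kappa^{O(mkf)}$, since this bounds the number of short lines in a thick lattice. By \eqref{eq:tails}, the integral of $\mathsf d^f|\mathsf c|$ over these $h$ is at most $\kappa^{O(mkf)}e^{-\kappa/20}$. As $\kappa\asymp f^{10}$, we conclude that
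\[\langle\Xi,\Sigma\Psi'_P\rangle=\langle\mc Z\Psi'',\Psi'_P\rangle_{\mc H}+o(1)=1+o(1).\]
The left side unfolds to an integral over $\Omega$ of periods of real translates of $\Xi$ against test functions. One of these periods is nonzero, so $\mc RP\ne0$ by Proposition \ref{prop:period}.\qed

\section{The Product Formula}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Consider a unimodular lattice in $X_0$. Its dual for the trace form is $\mathfrak d_E^{-1}$ times the lattice, and has minimum at least $\rd^{-1}$. By \cite{Ban93}, the lattice contains a basis of $X_0$ of length at most $2fk\,\rd\le\kappa$ at all places. Take the monomials of degree $w$ in the associated linear forms, and sum them against $\chi$ over the stabilizer of a double coset. This gives a spanning set of $S_0$ consisting of forms with $\|P\|_\iota\le1$ for $p<\infty$, and $\|P\|_\iota\le2^f\kappa^w$ for $p=\infty$.

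Let $d=\lceil\frac12\dim S_0\rceil$, which is negligible. By Theorem \ref{thm:rank}, there are forms $P^{(1)},\dots,P^{(d)}$ in this set and points $h_1,\dots,h_d$ such that
\[\mc D=\det\bigl(P^{(i)}_m(h_{i'})(b)\bigr)_{i,i'}\]
is a nonzero algebraic number. Put $C_\iota=\prod_{j=0}^{m-1}C_{j,\iota}$. The vector $b$ has norm $1$ and lies in every lattice $h_{i'}\Lambda_m$. So Proposition \ref{prop:size} gives
\[|\iota\mc D|\le C_\iota^d\quad(p\ne N,\infty),\qquad|\iota\mc D|\le(d\,2^f\kappa^wC_\iota)^d\quad(p=\infty).\]

Let $p=N$. By Lemma \ref{lem:hecke}, at each $\fq$ we have
\[P_m\doteq\Theta_+^mT^{m/2}P\doteq T\Theta_-^mT^{-m/2-1}P.\]
If $\iota\sigma$ induces $\bar\fq$, we apply Proposition \ref{prop:size} and Lemma \ref{lem:det} to the first expression. Since $m\log N=o(k)$, we get
\[|\iota\mc D|\le C_\iota^de^{o(wd)}.\]
If $\iota\sigma$ induces $\fq$, we use the second expression. By \eqref{eq:isometry}, the leading operator $T$ gives a bound on the lattice $h_{i'}\Lambda_m^+$, which contains $b/N$. Therefore
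\[|\iota\mc D|\le N^{-wd}C_\iota^de^{o(wd)}.\]
Each case occurs for half of the embeddings.

We now apply the product formula to $\mc D$ and divide by $wd$. This gives
\[0\le\sum_{j=0}^{m-1}\Bigl(\Delta+\frac12\log(cn_j)+o(1)\Bigr)-\frac12\log N+O(\log\kappa).\]
By \eqref{eq:N}, the right side equals $m\Delta+o(m)+O(\log\kappa)$. The number $\Delta$ does not depend on $m$, and $\log\kappa\asymp(\log m)^2$. Letting $m\to\infty$ proves that $\Delta\ge0$.
\end{proof}

\end{document}
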